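\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\T}{\mathcal{T}}
\newcommand{\AH}{\mathcal{AH}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Minimal Surfaces for Doubly-Degenerate Punctured Torus Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the quotient of $\HH$ by any doubly-degenerate punctured torus group contains an incompressible minimal surface. With at most countably many exceptions it contains infinitely many stable ones, as Uhlenbeck's conjecture predicts. The possible exceptions come from bundles fibered by minimal surfaces, and we prove that, up to cyclic covers, there are at most finitely many such punctured torus bundles. The same results hold for the closed orbifold given by a torus with one cone point of angle $\pi$.
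\end{abstract}

\maketitle

\section{Introduction}

Uhlenbeck \cite{UHL83} showed that a quasi-Fuchsian manifold which is close to being Fuchsian has only one minimal surface, and she expected many to appear as the manifold degenerates. Sanders \cite{SAN17} proved that almost-Fuchsian groups have no doubly-degenerate geometric limits. He also recorded the conjecture, implicit in Uhlenbeck's work, that every doubly-degenerate manifold contains infinitely many stable incompressible minimal surfaces. It is not known in general that such a manifold contains even one incompressible minimal surface \cite{HL21}. The obstacle is that an end might be asymptotic to a manifold foliated by minimal surfaces, and whether foliations of this kind exist is itself an old problem.

This paper treats all three questions for the family in which doubly-degenerate groups were first found \cite{JOR77}. Let $\Sigma$ be a torus with one marked point, which is either a puncture or a cone point of angle $\pi$. Let $M=\HH/\rho(\pi_1\Sigma)$, where $\rho$ is discrete, faithful and parabolic at the puncture. By a \emph{minimal surface in $M$} we mean a complete minimal immersion of $\Sigma$, of finite area, which induces $\rho$.

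The strategy is as follows. The Teichm\"uller space of $\Sigma$ is the upper half-plane, and minimal surfaces in $M$ are the critical points of an energy function on it. In \S\ref{sec:valleys} we show that a non-isolated critical point lies on a properly embedded line of local minima, which we call a valley. Every surface along a valley has a positive Jacobi field. By \S\ref{sec:estimates}, the area of a surface with a positive Jacobi field depends only on its conformal structure, and not on $M$. This defines a real-analytic function on the modular orbifold which is constant on every valley, and it forces each valley to be periodic. Any two closed geodesics on the modular orbifold cross. Hence all valleys, for all $M$, lie over a single level set, which is a finite graph.

In \S\ref{sec:main} we draw the following conclusions.

\begin{theorem}\label{thm:finite}
Up to isometry, at most finitely many $M$ contain a non-isolated minimal surface. In particular, if a hyperbolic $\Sigma$-bundle over the circle is fibered by minimal surfaces of finite area, then its monodromy is conjugate in $\mathrm{PSL}(2,\mathbb Z)$ to a power of one of finitely many elements.
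\end{theorem}

\begin{theorem}\label{thm:many}
There is a set $\mathcal X\subset\mathbb R$, consisting of finitely many (possibly no) $\mathrm{PSL}(2,\mathbb Z)$-orbits of quadratic irrationals, with the following property. If $M$ has an ending lamination $\nu\notin\mathcal X$, then $M$ contains infinitely many stable minimal surfaces, whose conformal structures converge to $\nu$. In particular, all but countably many doubly-degenerate $M$ contain infinitely many stable minimal surfaces.
\end{theorem}

Because all valleys have the same area, the existence problem can be solved with no exceptions.

\begin{theorem}\label{thm:one}
Every doubly-degenerate $M$ contains a minimal surface.
\end{theorem}

The torus with a cone point of angle $\pi$ is covered by a closed surface of genus two, so in that case we obtain closed minimal surfaces in manifolds.

These theorems fall short of the full conjectures in two ways. The proofs use that Teichm\"uller space has complex dimension one, and they say nothing about a general closed surface. We also do not show that the exceptional set is empty, nor do we bound its size. The minimal surfaces we produce are immersed; we do not address embeddedness.

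\subsection{Historical context}

The non-existence of one-parameter families of closed minimal surfaces in hyperbolic $3$-manifolds is a conjecture associated with Anderson \cite{AND83}, Hass and Thurston, and Uhlenbeck \cite{UHL83}. Hass \cite{HAS15} and Huang and Wang \cite{HW19} exclude minimal fibrations in the presence of a suitable very short geodesic. Wolf and Wu \cite{WW20} exclude foliations whose speed is a function of the principal curvatures. Theorem \ref{thm:finite} needs neither hypothesis. To our knowledge it is the first finiteness theorem for minimal fibrations with a given fiber.

Minimal surfaces in manifolds of infinite volume were studied by Coskunuzer \cite{COS21} and by Coskunuzer, Huang, Lowe and Vargas Pallete \cite{CHLV25}. The latter authors prove an alternative for closed surfaces: either every doubly-degenerate manifold of bounded geometry contains a closed minimal surface, or some such manifold is foliated by them. The idea of extracting a foliation from an end without minimal surfaces is theirs. What is new here is enough control of the foliations to reach conclusions without knowing whether they exist.

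Several of our tools are classical. The use of energy on Teichm\"uller space goes back to \cite{SY79a,SU82}, and to Minsky \cite{MIN93} for degenerate ends. The fold in the Gauss equation was found by Uhlenbeck \cite{UHL83}. The comparison between the second variations of energy and area is due to Ejiri and Micallef \cite{EM08}, and the positive direction of the Hessian in Proposition \ref{prop:hessian} is related to Toledo's plurisubharmonicity theorem \cite{TOL12}.

\subsection{Plan of paper}

Background on Kleinian groups, the Gauss equation and harmonic maps is collected in \S\ref{sec:prelim}. In \S\ref{sec:estimates} we construct the area function and estimate the energy. The critical set of the energy is described in \S\ref{sec:valleys}. The three theorems are proved in \S\ref{sec:main}, which ends with an application to limits of quasi-Fuchsian groups.

\section{Preliminaries}\label{sec:prelim}

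Throughout, $\Sigma$ is the torus $\mathbb R^2/\mathbb Z^2$ with the origin either removed (the \emph{cusped case}) or made a cone point of angle $\pi$ (the \emph{closed case}). Its fundamental group is generated by $a$ and $b$, with the relation $[a,b]^2=1$ in the closed case. We put $\sigma=2\pi|\chi(\Sigma)|$, which is $2\pi$ or $\pi$ respectively. Functions and tensors on $\Sigma$ are understood as invariant objects on the universal cover.

\subsection{Kleinian groups}

The Teichm\"uller space $\T$ is the upper half-plane with its hyperbolic metric. A point $\tau$ represents the marked torus $X_\tau=\mathbb C/(\mathbb Z+\tau\mathbb Z)$, whose hyperbolic metric we call $h_\tau$. A subset of $\T$ is \emph{thick} if its image modulo $\Mod=\mathrm{PSL}(2,\mathbb Z)$ is relatively compact. The simple closed curve in the class $(p,q)$ is identified with its \emph{slope} $-p/q\in\partial\T$.

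Let $\AH$ be the space of conjugacy classes of discrete faithful representations $\rho:\pi_1\Sigma\to\mathrm{PSL}(2,\mathbb C)$, with $\rho([a,b])$ parabolic in the cusped case. The group $\Mod$ acts on $\AH$, and the quasi-Fuchsian representations form an open invariant subset.

By J\o rgensen's theorem \cite{JOR76}, a limit of discrete faithful representations of a non-elementary group is discrete and faithful. The traces $x,y,z$ of $a,b,ab$ satisfy $x^2+y^2+z^2-xyz=0$ in the cusped case and $x^2+y^2+z^2-xyz=2$ in the closed case. Hence a sequence in $\AH$ along which $x$ and $y$ are bounded has a convergent subsequence.

The next theorem collects results of Thurston \cite{THU}, Bonahon \cite{BON86}, Brock \cite{BRO00}, Minsky \cite{MIN99} and Brock, Canary and Minsky \cite{BCM12}. In the closed case they are applied equivariantly in a finite cover.

\begin{theorem}\label{thm:ends}
Let $\rho\in\AH$.
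\begin{enumerate}
\item The translation length $\ell_\rho(p,q)$ of simple closed curves extends to a continuous homogeneous function on $\mathbb R^2$. It vanishes for at most two slopes, which we call \emph{null}.
\item The irrational null slopes are the ending laminations of the degenerate ends. Each is a limit of slopes of simple closed curves of bounded length.
\item The group is doubly degenerate if and only if it has two irrational null slopes. These then determine the quotient up to isometry.
\item There is a $\rho$-equivariant pleated surface, whose domain is $(X_\tau,h_\tau)$ for some $\tau$.
\end{enumerate}
\end{theorem}

For (4) in the closed case one uses a maximal lamination with one leaf folded in half at the cone point. We also need a connectivity theorem.

\begin{theorem}[\cite{BOW98,TWZ08}]\label{thm:farey}
For $\rho\in\AH$ and $k\ge2$, the simple closed curves with $|\tr\rho(\gamma)|\le k$ span a connected subgraph of the Farey graph.
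\end{theorem}

\subsection{The Gauss equation}

An integrable holomorphic quadratic differential on a once-punctured torus has at most one simple pole, and so has no pole. It therefore equals $c\,dz^2$ for a constant $c$.

\begin{definition}
A \emph{germ} on $X_\tau$ is a pair $(g,\alpha)$, where $g=e^{2u}h_\tau$ with $u$ smooth and bounded, $\alpha=c\,dz^2$, and
\begin{equation}\label{eq:gauss}
K_g=-1-\kappa^2,\qquad \kappa=\|\alpha\|_g .
\end{equation}
\end{definition}

A germ determines an equivariant minimal immersion of the universal cover into $\HH$, uniquely up to isometry. Its second fundamental form is $\Re\alpha$ and its principal curvatures are $\pm\kappa$. Replacing $\alpha$ by $-\alpha$ gives the mirror image.

By elliptic estimates all derivatives of $u$ are bounded, and $\kappa\to0$ in the cusp. We use the H\"older spaces $C^{k,\beta}$ of tensors with uniformly bounded norm on the universal cover. Since $g$ is complete of finite area, we may integrate by parts in these spaces, and the maximum principle applies to bounded functions. In particular
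\begin{equation}\label{eq:GB}
\int_\Sigma(1+\kappa^2)\,dA_g=\sigma .
\end{equation}

The Jacobi operator and the second variation of area are
\[
L=\Delta_g+2\kappa^2-2,\qquad Q(f)=\int_\Sigma|\nabla f|^2+(2-2\kappa^2)f^2\,dA_g .
\]
The operator $L:C^{2,\beta}\to C^{0,\beta}$ is a compact perturbation of the invertible operator $\Delta_g-2$, so it is Fredholm of index zero.

A germ is \emph{stable} if $Q\ge0$. It is \emph{marginal} if $Lf=0$ for some bounded $f>0$, which forces $c\neq0$. The usual ground state arguments apply. For a marginal germ, $Q(\psi)=\int f^2|\nabla(\psi/f)|^2$, so the germ is stable, the kernel of $L$ is spanned by $f$, and the range of $L$ is the $L^2$-orthogonal complement of $f$. Conversely, a stable germ with $Q(f)=0$ for some nonzero $f\in C^{2,\beta}$ is marginal, because $|f|$ also minimizes $Q$.

We use the Schwarz lemma of Ahlfors and Yau \cite{YAU78} in two forms. A conformal metric $g$ with $K_g\le-1$, possibly with zeros, is at most the hyperbolic metric $h$. A complete conformal metric with $K_g\ge-C$ satisfies $h\le Cg$.

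\subsection{Energy}

\begin{theorem}[\cite{COR92,SY79b}]\label{thm:harmonic}
Let $Y$ be a compact Riemann surface with finitely many points removed, and let $\rho:\pi_1Y\to\mathrm{PSL}(2,\mathbb C)$ be non-elementary. If there is an equivariant map $\widetilde Y\to\HH$ of finite energy, then there is exactly one equivariant harmonic map of finite energy, and it minimizes energy.
\end{theorem}

By the Bochner formula, the derivatives of a harmonic map to $\HH$ are bounded locally in terms of its energy.

For $\rho\in\AH$ we apply the theorem to $X_\tau$ with the marked point removed. A map of finite energy exists: near that point, take an isometric embedding in the cusped case and a constant map in the closed case. Let $F_{\tau,\rho}$ be the harmonic map and $E(\tau,\rho)=E_\rho(\tau)$ its energy. The function $E$ is invariant under the diagonal action of $\Mod$.

Let $G(F)$ be the matrix with entries $\int\langle\partial_iF,\partial_jF\rangle$ in the coordinates of $\mathbb R^2/\mathbb Z^2$. Let $P_\tau$ be the inverse of the matrix of the flat metric of area one on $X_\tau$. The energy of $F$ on $X_\tau$ is then $\frac12\tr(P_\tau G(F))$.

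Applying the Cauchy--Schwarz inequality along the closed flat geodesics in the class $(p,q)$ gives
\begin{equation}\label{eq:length}
\ell_\rho(p,q)^2\le 2E(\tau,\rho)\,\frac{|p+q\tau|^2}{\Im\tau}.
\end{equation}
By continuity this holds for all $(p,q)\in\mathbb R^2$.

\section{Technical Estimates}\label{sec:estimates}

We first show that a marginal germ is determined by its conformal structure, up to the argument of $c$.

\begin{lemma}\label{lem:unique}
If $(g,c\,dz^2)$ and $(g',c'dz^2)$ are marginal germs on $X_\tau$, then $g=g'$ and $|c|=|c'|$.
\end{lemma}

\begin{proof}
We may assume $t=|c'/c|\ge1$. Write $g'=e^{2w}g$, and let $L$, $\kappa$ and $f$ belong to the first germ. The two Gauss equations give
\[
\Delta_gw=-1-\kappa^2+e^{2w}+t^2\kappa^2e^{-2w},
\]
so that
\[
Lw=(e^{2w}-1-2w)+\kappa^2(t^2e^{-2w}-1+2w).
\]
Both terms on the right are non-negative, while $\int fLw=\int wLf=0$. Hence $w=0$ and $t=1$.
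\end{proof}

If $X_\tau$ carries a marginal germ, let $A(\tau)$ be its area. The function $A$ is $\Mod$-invariant, and $A<\sigma$ by \eqref{eq:GB}.

\begin{proposition}\label{prop:area}
Suppose that some marginal germ exists. Then $A$ is defined and real-analytic on all of $\T$, and $A(\tau)\to\sigma$ as $\Im\tau\to\infty$. Consequently each level set of $A$ is a locally finite graph with finitely many $\Mod$-orbits of edges.
\end{proposition}

\begin{proof}
Let $\mathcal U\subset\T$ be the domain of $A$. We show first that $\mathcal U$ is open and that $A$ is analytic on it.

Let $\tau_0\in\mathcal U$. Using compactly supported Beltrami differentials, represent the nearby conformal structures by an analytic family of metrics $h^\tau$ which equal $h_{\tau_0}$ near the marked point. The squared $h^\tau$-norm $q_\tau$ of the differential $dz^2$ on $X_\tau$ depends analytically on $\tau$ in $C^{0,\beta}$. With $s=|c|^2$, the Gauss equation for $e^{2u}h^\tau$ is
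\[
\Phi(\tau,u,s):=\Delta_{h^\tau}u-K_{h^\tau}-e^{2u}-sq_\tau e^{-2u}=0,
\]
and $\Phi_u=e^{2u}L$. Consider the analytic system
\[
\Phi=0,\qquad \Phi_uf=0,\qquad \int f\,dA_{h_{\tau_0}}=1
\]
in the unknowns $(u,s,f)$. Its linearization at the marginal germ on $X_{\tau_0}$ is Fredholm of index zero.

Let $(\dot u,\dot s,\dot f)$ be in the kernel. Since $\Phi_s\le0$ is not identically zero, pairing the first equation with $f$ gives $\dot s=0$. Thus $\dot u=tf$ for a constant $t$. The second equation becomes $\Phi_u\dot f+t\,\Phi_{uu}f^2=0$, where $\Phi_{uu}=-4e^{2u}-4sq_\tau e^{-2u}<0$. Pairing with $f$ gives $t=0$, and the third equation then gives $\dot f=0$.

The implicit function theorem now provides solutions depending analytically on $\tau$. For $\tau$ near $\tau_0$, the function $f$ stays positive on a compact set outside of which $\kappa\le\frac12$. By the maximum principle it is positive everywhere, so these germs are marginal.

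Next we show that $\mathcal U$ is closed. A marginal germ gives a complete minimal immersion in $\HH$ with a positive Jacobi field. Schoen's curvature estimate for stable surfaces \cite{SCH83} gives $\kappa\le\kappa_0$ for a universal constant $\kappa_0$. By the Schwarz lemma,
\[
(1+\kappa_0^2)^{-1}h_\tau\le g\le h_\tau .
\]
Hence marginal germs over a convergent sequence in $\T$ subconverge to a germ, smoothly on compact sets. Outside a fixed compact set they all have $\kappa\le\frac12$, so their Jacobi fields attain their maxima in that set. Normalized to have maximum one, these fields subconverge to a bounded positive Jacobi field. Thus $\mathcal U=\T$.

Finally, the cylinder $\{0<\Im z<\Im\tau\}/\mathbb Z$ embeds in $X_\tau$ away from the marked point. On its middle circle we therefore have $g\le h_\tau\le(\pi/\Im\tau)^2|dz|^2$, and so $|c|\le\kappa_0(\pi/\Im\tau)^2$. By \eqref{eq:GB},
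\[
\sigma-A(\tau)\le\kappa_0\int\kappa\,dA_g=\kappa_0|c|\Im\tau\le\frac{\pi^2\kappa_0^2}{\Im\tau}.
\]
It follows that $A$ is non-constant and that its level sets are compact modulo $\Mod$. A proper real-analytic subset of the plane is a locally finite graph, which gives the last claim.
\end{proof}

We turn to the energy.

\begin{lemma}\label{lem:C1}
Each $E_\rho$ is $C^1$, and $E_\rho(\tau)$ and $dE_\rho(\tau)$ are continuous on $\T\times\AH$. The point $\tau$ is critical for $E_\rho$ if and only if $F_{\tau,\rho}$ is weakly conformal.
\end{lemma}

\begin{proof}
Let $(\tau_k,\rho_k)\to(\tau,\rho)$, with harmonic maps $F_k$ and $F$. Choose representatives with $\rho_k\to\rho$ and $\rho_k([a,b])=\rho([a,b])$. They are the holonomies of flat connections on a fixed bundle which converge smoothly and agree near the marked point. Using $F$ as a test section gives $\limsup E(\tau_k,\rho_k)\le E(\tau,\rho)$.

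The $F_k$ are therefore locally uniformly Lipschitz. The image of a base point is moved a bounded distance by $\rho_k(a)$ and $\rho_k(b)$. It stays bounded, since $\rho$ fixes no point at infinity. So a subsequence converges smoothly on compact sets to a $\rho$-equivariant map of energy at most $\liminf E(\tau_k,\rho_k)$. This map must be $F$, and the energies converge. No energy is lost at the marked point, so $G(F_k)\to G(F)$.

By minimality,
\[
\tr\big((P_{\tau'}-P_\tau)G(F_{\tau',\rho})\big)\le 2E_\rho(\tau')-2E_\rho(\tau)\le\tr\big((P_{\tau'}-P_\tau)G(F_{\tau,\rho})\big).
\]
Hence $dE_\rho=\frac12\tr(dP_\tau\,G(F_{\tau,\rho}))$, which is jointly continuous. It vanishes exactly when the Hopf differential of $F_{\tau,\rho}$ has mean zero. That differential is holomorphic and integrable, so it is constant.
\end{proof}

\begin{lemma}\label{lem:compact}
\begin{enumerate}
\item A sublevel set of $E_\rho$ accumulates on $\partial\T$ only at null slopes.
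\item If $\{\tau_k\}$ is thick and $E(\tau_k,\rho_k)$ is bounded, then, after passing to a subsequence, there are $\phi_k\in\Mod$ such that $\phi_k^{-1}(\tau_k,\rho_k)$ converges in $\T\times\AH$.
\item If $E(\tau_k,\rho_k)\le\sigma-\eta$ for some $\eta>0$, then $\{\tau_k\}$ is thick.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we may assume that the accumulation point is finite. Taking $(p,q)=(-\Re\tau,1)$ in \eqref{eq:length} gives $\ell_\rho(p,q)^2\le2E_\rho(\tau)\Im\tau$, which tends to zero. For (2), move $\tau_k$ into a compact set. Then \eqref{eq:length} bounds the traces of $a$ and $b$.

If (3) fails, we may assume $\Im\tau_k\to\infty$. Then $\ell_{\rho_k}(a)\to0$ by \eqref{eq:length}. The tori $X_{\tau_k}$ contain an exhaustion of the marked cylinder $Y=\mathbb C/\mathbb Z$, whose fundamental group is generated by $a$ and $bab^{-1}$. Conjugate so that the harmonic maps send a base point of $\widetilde Y$ to a fixed point of $\HH$. A subsequence then converges to a harmonic map on $Y$, minus the marked point, of energy at most $\sigma-\eta$.

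This map is equivariant for a limit representation of $\pi_1Y$, which is discrete and faithful by J\o rgensen's theorem. So $a$ and $bab^{-1}$ become parabolic. The limit is thus the Fuchsian group uniformizing $Y$, which is the triangle group of type $(\infty,\infty,\infty)$ or $(2,\infty,\infty)$. By Theorem \ref{thm:harmonic}, the limit map is the isometric embedding onto the invariant plane. Its energy is $\sigma$, a contradiction.
\end{proof}

For an ending lamination $\nu$ of $\rho$, put
\[
m(\nu)=\liminf_{\tau\to\nu}E_\rho(\tau).
\]

\begin{lemma}\label{lem:gap}
We have $m(\nu)<\sigma$.
\end{lemma}

\begin{proof}
There are curves of bounded trace whose slopes converge to $\nu$. By Theorem \ref{thm:farey}, each has a Farey neighbor of bounded trace. Let $\phi_k\in\Mod$ carry $(a,b)$ to these pairs. As $\nu$ is irrational, the Farey edges shrink to $\nu$, so $\phi_k(\tau)\to\nu$ for every $\tau\in\T$.

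A subsequence of $\phi_k^{-1}\rho$ converges to some $\rho'\in\AH$. The representation $\rho'$ is not Fuchsian, since the quasi-Fuchsian locus is open. A pleated surface for $\rho'$ with domain $X_\tau$ has energy $\sigma$. If it were harmonic, it would be a smooth minimal immersion of curvature $-1$. It would then be totally geodesic, and $\rho'$ would be Fuchsian. Therefore
\[
m(\nu)\le\lim_{k\to\infty} E(\phi_k\tau,\rho)=E(\tau,\rho')<\sigma. \qedhere
\]
\end{proof}

\section{Valleys of the energy}\label{sec:valleys}

Fix $\rho\in\AH$. We begin by identifying the critical points of $E_\rho$.

\begin{proposition}\label{prop:germ}
If $\tau$ is a critical point of $E_\rho$, then $F_{\tau,\rho}$ is the minimal immersion of a germ on $X_\tau$, of area $E_\rho(\tau)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:C1}, $F=F_{\tau,\rho}$ is a branched minimal immersion away from the marked point $z=0$. Write its metric as $g=e^{2w}|dz|^2$ and its second fundamental form as $\Re(\varphi\,dz^2)$, with $\varphi$ holomorphic. If the branch points $p_j$ have orders $n_j$, then away from $0$
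\[
\Delta w=e^{2w}+|\varphi|^2e^{-2w}+2\pi\sum n_j\delta_{p_j}.
\]
By the Schwarz lemma, $g$ is at most the hyperbolic metric of the punctured torus. So $v=w+\log|z|$ is bounded above near $0$ and extends subharmonically. Let $2\pi\theta\ge0$ be the mass of $\Delta v$ at $0$. Integrating over the torus gives
\[
\int(1+\kappa^2)\,dA_g+2\pi\sum n_j=2\pi(1-\theta).
\]
Hence there are no branch points and $\theta<1$. Moreover $\int|\varphi|=\int\kappa\,dA_g$ is finite, so $\varphi$ is a constant $c$.

In the closed case, $F$ extends smoothly in the coordinate $\sqrt z$, by removal of singularities. Then $\theta=d/2$, where $d\ge1$ is the local degree. So $d=1$, and $F$ is an immersion.

In the cusped case it remains to bound $g$ from below. The lengths of the circles $|z|=r$ tend to zero and their holonomy is parabolic, so $F$ goes to infinity in the cusp. Thus $g$ is complete. Since $v\le\theta\log|z|+O(1)$, this gives $\theta=0$.

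As $\Delta v$ has no atom at $0$, the function $e^{-v}$ lies in $L^p$ near $0$ for every finite $p$ \cite{BM91}. So the density $|c|^2e^{-2w}=|cz|^2e^{-2v}$ has a bounded logarithmic potential $\psi$ near $0$. Extend $\psi$ smoothly over the torus. The metric $e^{-2\psi}g$ is complete, and its curvature near the puncture is $-e^{2\psi}$, which is bounded. The Schwarz lemma gives $h_\tau\le Cg$.
\end{proof}

Conversely, a complete metric of finite area on a punctured torus is conformal to some $X_\tau$. By Theorem \ref{thm:harmonic}, minimal surfaces in $M$ therefore correspond bijectively to critical points of $E_\rho$. We call a minimal surface \emph{isolated} if its critical point is.

Fix a critical point $\tau$, with germ $(g,\alpha)$, shape operator $B$ and complex structure $J$. Regard the tensors $\Re(c'dz^2)$, $c'\in\mathbb C$, as trace-free symmetric endomorphisms. They form a plane $\mathcal Q$, and we let $\Pi$ be the $L^2(g)$-orthogonal projection onto it. We identify $T_\tau\T$ with $\mathcal Q$ in the standard way: for trace-free symmetric $S$, the path of metrics $g(e^{tS}\cdot,\cdot)$ has velocity $\Pi S$.

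\begin{proposition}\label{prop:hessian}
The function $E_\rho$ is real-analytic near $\tau$, and its Hessian at $\tau$ has the following properties.
\begin{enumerate}
\item It has a positive eigenvalue.
\item If it is positive semidefinite, then the germ is stable.
\item If it is degenerate, then the germ is marginal and the kernel is spanned by $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a plane $\mathcal S$ of trace-free symmetric endomorphism fields, supported away from the marked point, on which $\Pi$ is an isomorphism. The metrics $g_S=g(e^S\cdot,\cdot)$, $S\in\mathcal S$, give an analytic chart of $\T$ at $\tau$.

Put $F=F_{\tau,\rho}$. For an equivariant section $V\in C^{2,\beta}$ of $F^*T\HH$, let $\mathcal E(S,V)$ be the $g_S$-energy of $\exp_FV$. Both $\mathcal E$ and the tension field are analytic in $(S,V)$. The derivative of the tension field in $V$ at the origin is
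\[
V\longmapsto\Delta V-V^{\top}-2V^{\perp},
\]
which is invertible by the maximum principle and Schauder estimates. So there is an analytic family $V(S)$ for which $\exp_FV(S)$ is $g_S$-harmonic. These maps have finite energy, and hence $E_\rho(S)=\mathcal E(S,V(S))$ is analytic. Since $D^2\mathcal E$ is positive in the $V$-directions,
\begin{equation}\label{eq:schur}
D^2E_\rho(S)=\min_VD^2\mathcal E(S,V).
\end{equation}

Write $V=\xi+fN$, with $\xi$ tangent and $N$ the unit normal. The trace-free part of the first variation of the induced metric is $D\xi+2fB$, where $D\xi$ is the trace-free part of the Lie derivative of $g$. If a metric has eigenvalues $e^{r\pm s}$ relative to $g_S$, its energy density exceeds its area density by $e^r(\cosh s-1)$. Therefore
\[
D^2\mathcal E(S,V)=Q(f)+\tfrac12\|D\xi+2fB-S\|_{L^2}^2 .
\]
A trace-free symmetric $L^2$ tensor is orthogonal to every $D\xi$ exactly when it is the real part of a holomorphic quadratic differential. Such a differential is integrable, because the area is finite. So the tensors $D\xi$ are dense in $\mathcal Q^\perp$, and \eqref{eq:schur} becomes
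\begin{equation}\label{eq:hess}
D^2E_\rho(S)=\min_f\Big(Q(f)+\tfrac12\|\Pi(2fB-S)\|_{L^2}^2\Big).
\end{equation}

If $B=0$, then $Q$ and the Hessian are both positive definite, and we are done. Otherwise $B$ and $JB$ form a basis of $\mathcal Q$ which is orthogonal at every point of $\Sigma$. Write $\Pi S=xB+yJB$. By pointwise orthogonality, $\Pi(2fB)=\mu(f)B$ for a linear functional $\mu$. With $b_0=\frac12\|B\|^2_{L^2}$, formula \eqref{eq:hess} reads
\[
D^2E_\rho(S)=\lambda x^2+b_0y^2,\qquad \lambda x^2=\min_f\Big(Q(f)+b_0\big(x-\mu(f)\big)^2\Big).
\]
This proves (1). Taking $x=\mu(f)$ gives $Q(f)\ge\lambda\mu(f)^2$, which proves (2).

If the Hessian is degenerate, then $\lambda=0$. The kernel is $\{y=0\}$, and the germ is stable. The minimizer $f$ for $x=1$ then has $Q(f)=0$ and $\mu(f)=1$. So $f\ne0$, and the germ is marginal.
\end{proof}

\begin{definition}
A \emph{valley} of $\rho$ is a component of the critical set of $E_\rho$ which is not a single point.
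\end{definition}

\begin{proposition}\label{prop:valley}
Every non-isolated critical point lies in a valley. A valley is a properly embedded smooth line in $\T$, along which the germs are marginal and $E_\rho=A$ is constant. Any arc of a valley determines $\rho$ up to conjugation in $\mathrm{Isom}(\HH)$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:hessian}(1) and the splitting lemma, near a critical point there are analytic coordinates $(x,y)$ in which $E_\rho=y^2+e(x)$. If the critical point is not isolated, then $e$ is constant. The critical set is then locally a smooth curve, tangent to the kernel of the Hessian, and $E_\rho$ is larger on both sides of it.

So a valley is a properly embedded line or a circle. Inside a circle $E_\rho$ would have an interior maximum, which Proposition \ref{prop:hessian}(1) forbids. By Proposition \ref{prop:hessian}(3), the germs along a valley are marginal, so $E_\rho=A$ there.

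At a point $\tau$ of a valley, Lemma \ref{lem:unique} shows that $\tau$ determines $g$ and $|c|$. The tangent line is spanned by $B$, so it determines $c$ up to sign. This determines the immersion up to isometry, and hence its holonomy.
\end{proof}

\section{Main results}\label{sec:main}

Let $\mathcal V$ be the set of pairs $(\gamma,\rho)$, where $\rho\in\AH$ and $\gamma$ is a valley of $\rho$. The group $\Mod$ acts on $\mathcal V$.

\begin{theorem}\label{thm:valleys}
\begin{enumerate}
\item Each $(\gamma,\rho)\in\mathcal V$ is invariant under a hyperbolic element $\phi\in\Mod$. The line $\gamma$ joins the two fixed points of $\phi$, and these are the ending laminations of $\rho$.
\item The energy takes the same value $A_0$ on all valleys of all representations.
\item There are finitely many $\Mod$-orbits in $\mathcal V$, and only finitely many pairs $(\gamma,\rho)$ have $\gamma$ meeting a given compact subset of $\T$.
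\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $\mathcal V\neq\emptyset$, so that Proposition \ref{prop:area} applies. A valley $\gamma$ lies in a level set of $A$ and is a union of infinitely many of its edges. By Proposition \ref{prop:valley}, each edge belongs to at most two elements of $\mathcal V$.

There are finitely many orbits of edges in the level set. So there are an edge $e$ and infinitely many $\phi_j\in\Mod$ with $\phi_j(e)\subset\gamma$. The pairs $\phi_j^{-1}(\gamma,\rho)$ take at most two values. Hence the stabilizer of $(\gamma,\rho)$ is infinite, and it contains an element $\phi$ of infinite order.

Suppose $\phi$ is parabolic. After a change of generators it is the automorphism $(a,b)\mapsto(a,ba^k)$ with $k\ne0$. An isometry conjugating $\rho$ to $\rho\circ\phi$ centralizes the non-elementary group $\rho\langle a,bab^{-1}\rangle$, so it is trivial. Then $\rho(a^k)=1$, which is impossible.

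Thus $\phi$ is hyperbolic. It acts on the line $\gamma$ with compact quotient, so $\gamma$ joins its fixed points. These are irrational, and they are null by Lemma \ref{lem:compact}(1). This proves (1).

For (2), take two valleys, possibly of different representations. Move each by $\Mod$ so that the corresponding axis meets the standard fundamental domain. The endpoints then bound intervals $I$ and $I'$ of length at least $\sqrt3$, say with $|I|\ge|I'|$. Translate the second valley by an integer so that the interior of $I'$ contains the right endpoint of $I$. The left endpoint of $I'$ then lies in the interior of $I$. The two pairs of endpoints are now linked, so the valleys intersect. The invariant function $A$ is constant on each, and so it takes the same value on both.

By (2), all valleys lie in the single graph $\{A=A_0\}$. It is locally finite, it has finitely many orbits of edges, and each edge belongs to at most two elements of $\mathcal V$. This proves (3).
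\end{proof}

Let $\mathcal X\subset\partial\T$ be the set of endpoints of valleys. By Theorem \ref{thm:valleys}, it consists of finitely many $\Mod$-orbits of quadratic irrationals.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
If $M$ has a non-isolated minimal surface, then $\rho$ has a valley. The first statement therefore follows from Theorem \ref{thm:valleys}(3).

Suppose a bundle with monodromy $\psi$ is fibered by minimal surfaces. Its infinite cyclic cover contains uncountably many minimal surfaces, so one of them is not isolated. The fixed points of $\psi$ are the ending laminations of this cover, and so they are the endpoints of a valley. Up to $\Mod$ there are finitely many such pairs of points, and the subgroup fixing both points of a pair is cyclic.
\end{proof}

\subsection{Degenerate ends}

Let $W\subset\T\times\AH$ be the union of the sets $\gamma\times\{\rho\}$ over $(\gamma,\rho)\in\mathcal V$. These sets are closed and disjoint. By Theorem \ref{thm:valleys} they form a locally finite family, and $W/\Mod$ is compact.

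Since $\Mod$ acts properly on $\T\times\AH$, it preserves a metric there, which we may take to dominate the distance in $\T$. Choose $0<\delta<1$ such that distinct sets $\gamma\times\{\rho\}$ are at least $3\delta$ apart. Let $\mathcal N$ be the open $\delta$-neighborhood of $W$. Every connected subset of $\mathcal N$ projects into the $1$-neighborhood of a single valley.

\begin{proposition}\label{prop:end}
Let $\nu$ be an ending lamination of $\rho\in\AH$, and suppose that the local minima of $E_\rho$ do not accumulate at $\nu$. Then $\nu\in\mathcal X$ and $m(\nu)=A_0$.
\end{proposition}

\begin{proof}
Write $m=m(\nu)$. By Lemma \ref{lem:gap}, $m<\sigma$.

\emph{Step 1. For every $\varepsilon>0$ there are paths in $\{E_\rho<m+\varepsilon\}$ which start in a fixed compact set and whose endpoints tend to $\nu$.}

Choose a closed half-plane $U\subset\T$ which is a neighborhood of $\nu$, contains no local minimum, and has no other null slope in its closure. By Lemma \ref{lem:compact}(1), the set $K=\partial U\cap\{E_\rho\le m+\varepsilon\}$ is compact.

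Take $\tau_k\to\nu$ with $E_\rho(\tau_k)<m+\varepsilon$, and let $C_k$ be the component of $\{E_\rho<m+\varepsilon\}$ containing $\tau_k$. Suppose some $C_k$ lies in $U$. It is not relatively compact, since otherwise it would contain a local minimum. It therefore accumulates at $\nu$, and we use paths in $C_k$ starting at $\tau_k$. If no $C_k$ lies in $U$, then $C_k$ contains a path from $K$ to $\tau_k$ for all large $k$.

\emph{Step 2. Suppose $\tau_k\to\nu$, and $\tau_k$ is joined to a point at distance one by a path on which $E_\rho\le m+o(1)$. Then $(\tau_k,\rho)\in\mathcal N$ for all large $k$, and $m=A_0$.}

It is enough to prove this along a subsequence of any given subsequence. By Lemma \ref{lem:compact}(3) and (2), we may assume that $\phi_k^{-1}(\tau_k,\rho)\to(\tau',\rho')$ for some $\phi_k\in\Mod$.

For each fixed $\tau$, the points $\phi_k(\tau)$ stay a bounded distance from $\tau_k$, so they tend to $\nu$. Hence $E_{\rho'}\ge m$ everywhere. Stop the paths when they first reach distance one, and move them by $\phi_k^{-1}$. They subconverge in the Hausdorff topology to a continuum of diameter at least one, which contains $\tau'$ and on which $E_{\rho'}=m$.

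So $\tau'$ is a non-isolated critical point of $E_{\rho'}$. Thus $(\tau',\rho')\in W$ and $m=A_0$. Since $\mathcal N$ is open and invariant, the claim follows.

\emph{Step 3.} By Step 1, a sequence as in Step 2 exists, so $m=A_0$. Step 2 also gives $\varepsilon>0$ and a half-plane neighborhood $U'\subset U$ of $\nu$ with the following property. Every point $\tau$ on a path of diameter at least two in $U'\cap\{E_\rho<m+\varepsilon\}$ satisfies $(\tau,\rho)\in\mathcal N$.

Take the paths of Step 1 for this $\varepsilon$, and shrink $U'$ so that it misses their starting points. Keep the part of each path after its last visit to $\partial U'$. These subpaths start in the compact set $\partial U'\cap\{E_\rho\le m+\varepsilon\}$, and their endpoints tend to $\nu$. All but finitely many have diameter at least two, and each of those stays within distance one of a single valley.

By Theorem \ref{thm:valleys}(3), only finitely many valleys come within distance one of the compact set. One of them therefore accumulates at $\nu$, and $\nu\in\mathcal X$.
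\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:many}]
If $\nu\notin\mathcal X$, then local minima of $E_\rho$ accumulate at $\nu$ by Proposition \ref{prop:end}. They are stable minimal surfaces, by Propositions \ref{prop:germ} and \ref{prop:hessian}(2). By Theorem \ref{thm:ends}(3), only countably many doubly-degenerate $M$ have both ending laminations in $\mathcal X$.
\end{proof}

In the remaining cases the two ends have the same limiting area, and a mountain pass argument applies.

\begin{proof}[Proof of Theorem \ref{thm:one}]
Let $\nu^\pm$ be the ending laminations of $\rho$, and suppose that $E_\rho$ has no critical point. By Proposition \ref{prop:end}, valleys exist and
\begin{equation}\label{eq:both}
m(\nu^+)=m(\nu^-)=A_0 .
\end{equation}
Choose a smooth unit vector field $Z$ on $\T$ with $dE_\rho(Z)\le-\frac12|dE_\rho|$. Its flow is complete. We claim that $E_\rho$ decreases to $A_0$ along every forward orbit $\tau(t)$.

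The energy converges along the orbit. Each unit of time spent near a given compact set costs a definite amount of energy, so the orbit eventually leaves every compact set. By Lemma \ref{lem:compact}(1) it tends to $\nu^+$ or $\nu^-$. These points are irrational, so the orbit cannot remain in the disjoint union of the $\Mod$-translates of $\{\Im\tau>2\}$.

There are therefore times $t_k\to\infty$ for which $\{\tau(t_k)\}$ is thick. We may assume that $\phi_k^{-1}(\tau(t_k),\rho)\to(\tau',\rho')$. Follow the orbit from $\tau(t_k)$ until it first reaches distance one from that point, and move this segment by $\phi_k^{-1}$. The segments subconverge to a continuum of diameter at least one which contains $\tau'$.

Suppose $dE_{\rho'}$ were nonzero at a point of this continuum. By Lemma \ref{lem:C1}, the orbit would then lose a definite amount of energy after each time $t_k$, which is impossible. So $\tau'$ is a non-isolated critical point of $E_{\rho'}$, and
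\[
\lim_{t\to\infty}E_\rho(\tau(t))=E_{\rho'}(\tau')=A_0 .
\]
This proves the claim. In particular $E_\rho>A_0$ everywhere.

Let $\ell\subset\T$ be a geodesic separating $\nu^+$ from $\nu^-$. Its endpoints are not null, so $E_\rho$ attains a minimum $A_1>A_0$ on $\ell$. The set $\{E_\rho<A_1\}$ is thus the disjoint union of two open sets $O^\pm$, one on each side of $\ell$. Both are non-empty by \eqref{eq:both}, and both are invariant under the forward flow.

By the claim, every forward orbit enters exactly one of them. The points whose orbits enter $O^+$ and those whose orbits enter $O^-$ then divide $\T$ into two disjoint non-empty open sets. This contradicts the connectedness of $\T$.
\end{proof}

\subsection{Limits of quasi-Fuchsian groups}

We close with a counterpart of the main theorem of \cite{SAN17}, for algebraic limits. The bound on principal curvatures is replaced by a bound on the number of minimal surfaces.

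\begin{corollary}
Every quasi-Fuchsian $\rho\in\AH$ has finitely many minimal surfaces. If quasi-Fuchsian representations $\rho_k$ have a bounded number of stable minimal surfaces and converge to $\rho\in\AH$, then every ending lamination of $\rho$ lies in $\mathcal X$. In particular, at most countably many doubly-degenerate groups arise as such limits.
\end{corollary}

\begin{proof}
A quasi-Fuchsian representation has no null slopes, so it has no valleys and its energy is proper. Its critical points are isolated and have energy at most $\sigma$ by \eqref{eq:GB}. Hence they are finite in number.

Suppose the limit $\rho$ has an ending lamination outside $\mathcal X$. Then $\rho$ has no valley, by Theorem \ref{thm:valleys}(1), so the infinitely many local minima given by Proposition \ref{prop:end} are strict. By Lemma \ref{lem:C1}, any finite number of them persist as local minima of $E_{\rho_k}$ for large $k$. The number of stable minimal surfaces of $\rho_k$ therefore tends to infinity, contrary to the hypothesis.
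\end{proof}

\begin{thebibliography}{CHLV25}

\bibitem[And83]{AND83} M.~T. Anderson. Complete minimal hypersurfaces in hyperbolic $n$-manifolds. {\em Comment. Math. Helv.}, 58:264--290, 1983.

\bibitem[BCM12]{BCM12} J.~Brock, R.~Canary and Y.~Minsky. The classification of Kleinian surface groups, II: The ending lamination conjecture. {\em Ann. of Math.}, 176:1--149, 2012.

\bibitem[BM91]{BM91} H.~Brezis and F.~Merle. Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions. {\em Comm. Partial Differential Equations}, 16:1223--1253, 1991.

\bibitem[Bon86]{BON86} F.~Bonahon. Bouts des vari\'et\'es hyperboliques de dimension 3. {\em Ann. of Math.}, 124:71--158, 1986.

\bibitem[Bow98]{BOW98} B.~Bowditch. Markoff triples and quasifuchsian groups. {\em Proc. London Math. Soc.}, 77:697--736, 1998.

\bibitem[Bro00]{BRO00} J.~Brock. Continuity of Thurston's length function. {\em Geom. Funct. Anal.}, 10:741--797, 2000.

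\bibitem[CHLV25]{CHLV25} B.~Coskunuzer, Z.~Huang, B.~Lowe and F.~Vargas Pallete. Existence of minimal surfaces in infinite volume hyperbolic 3-manifolds. arXiv:2502.13795.

\bibitem[Cor92]{COR92} K.~Corlette. Archimedean superrigidity and hyperbolic geometry. {\em Ann. of Math.}, 135:165--182, 1992.

\bibitem[Cos21]{COS21} B.~Coskunuzer. Minimal surfaces in hyperbolic 3-manifolds. {\em Comm. Pure Appl. Math.}, 74:114--139, 2021.

\bibitem[EM08]{EM08} N.~Ejiri and M.~Micallef. Comparison between second variation of area and second variation of energy of a minimal surface. {\em Adv. Calc. Var.}, 1:223--239, 2008.

\bibitem[Has15]{HAS15} J.~Hass. Minimal fibrations of hyperbolic 3-manifolds. Preprint, 2015.

\bibitem[HL21]{HL21} Z.~Huang and B.~Lowe. Beyond almost Fuchsian space. arXiv:2104.11284.

\bibitem[HW19]{HW19} Z.~Huang and B.~Wang. Complex length of short curves and minimal fibrations of hyperbolic three-manifolds fibering over the circle. {\em Proc. London Math. Soc.}, 118:1305--1327, 2019.

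\bibitem[J\o r76]{JOR76} T.~J\o rgensen. On discrete groups of M\"obius transformations. {\em Amer. J. Math.}, 98:739--749, 1976.

\bibitem[J\o r77]{JOR77} T.~J\o rgensen. Compact 3-manifolds of constant negative curvature fibering over the circle. {\em Ann. of Math.}, 106:61--72, 1977.

\bibitem[Min93]{MIN93} Y.~Minsky. Teichm\"uller geodesics and ends of hyperbolic 3-manifolds. {\em Topology}, 32:625--647, 1993.

\bibitem[Min99]{MIN99} Y.~Minsky. The classification of punctured-torus groups. {\em Ann. of Math.}, 149:559--626, 1999.

\bibitem[San17]{SAN17} A.~Sanders. Domains of discontinuity for almost-Fuchsian groups. {\em Trans. Amer. Math. Soc.}, 369:1291--1308, 2017.

\bibitem[Sch83]{SCH83} R.~Schoen. Estimates for stable minimal surfaces in three-dimensional manifolds. In {\em Seminar on Minimal Submanifolds}, Ann. of Math. Stud. 103, pages 111--126. Princeton Univ. Press, 1983.

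\bibitem[SU82]{SU82} J.~Sacks and K.~Uhlenbeck. Minimal immersions of closed Riemann surfaces. {\em Trans. Amer. Math. Soc.}, 271:639--652, 1982.

\bibitem[SY79a]{SY79a} R.~Schoen and S.-T. Yau. Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature. {\em Ann. of Math.}, 110:127--142, 1979.

\bibitem[SY79b]{SY79b} R.~Schoen and S.-T. Yau. Compact group actions and the topology of manifolds with non-positive curvature. {\em Topology}, 18:361--380, 1979.

\bibitem[Thu]{THU} W.~Thurston. {\em The geometry and topology of three-manifolds}. Princeton lecture notes, 1979.

\bibitem[Tol12]{TOL12} D.~Toledo. Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space. {\em Geom. Funct. Anal.}, 22:1015--1032, 2012.

\bibitem[TWZ08]{TWZ08} S.~P. Tan, Y.~L. Wong and Y.~Zhang. Generalized Markoff maps and McShane's identity. {\em Adv. Math.}, 217:761--813, 2008.

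\bibitem[Uhl83]{UHL83} K.~Uhlenbeck. Closed minimal surfaces in hyperbolic 3-manifolds. In {\em Seminar on Minimal Submanifolds}, Ann. of Math. Stud. 103, pages 147--168. Princeton Univ. Press, 1983.

\bibitem[WW20]{WW20} M.~Wolf and Y.~Wu. Non-existence of geometric minimal foliations in hyperbolic three-manifolds. {\em Comment. Math. Helv.}, 95:167--182, 2020.

\bibitem[Yau78]{YAU78} S.-T. Yau. A general Schwarz lemma for K\"ahler manifolds. {\em Amer. J. Math.}, 100:197--203, 1978.

\end{thebibliography}

\end{document}
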